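\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\U{\mathrm{U}}
\def\tr{\mathrm{tr}}
\def\Tr{\mathrm{Tr}}
\def\orb{\mathrm{orb}}
\def\dv{\mathrm{div}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\def\bC{\mathbb{C}}
\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\bt{\boldsymbol{\tau}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\cD{\mathcal{D}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Discontinuity of microstate free entropy]
{Microstate free entropy jumps along the liberation and semicircular flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orbital free entropy $\chi_\orb$ of two self-adjoint variables can
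jump at a positive time of the liberation process. Likewise, for every $n\ge2$, the
microstate free entropy $\chi$ of $n$ variables can jump at a positive time of the
semicircular deformation. The entropies are finite at all positive times. Hence neither
satisfies a de Bruijn identity for any notion of Fisher information. The proof combines
property (T) with a logarithmic Sobolev inequality for $\chi_\orb$.
\end{abstract}

\maketitle

\section*{Introduction}

Classical entropy is recovered by integrating Fisher information along the heat flow.
Voiculescu made this fact, the de Bruijn identity, into the definition of the
non-microstate free entropy $\chi^*$ \cite{V5} and of the mutual free information $i^*$
\cite{V6}. The flows he used are the semicircular deformation and the liberation
process. The unification problem asks whether the quantities defined by counting matrices
are given by the same integrals. For the microstate free entropy \cite{V2} this is the
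question whether $\chi=\chi^*$. For the orbital free entropy it is the conjecture
$$
-\chi_\orb(X,Y)=i^*(W^*(X);W^*(Y))
$$
of Hiai, Miyamoto and Ueda \cite{HMU}.

We show that the microstate quantities cannot be written as integrals along these flows
at all. Let $v(t)$ be a free unitary Brownian motion and $(S_i)$ a semicircular system.
We construct variables with finite-dimensional approximants for which
\begin{equation}\label{F-0.1}
t\mapsto\chi_\orb(X_1,v(t)X_2v(t)^*)
\end{equation}
is finite on $(0,\infty)$ and jumps at some $t_c>0$ (Theorem \ref{T-4.1}). All but an
arbitrarily small fraction of $-\chi_\orb$ can be lost at that instant. We do the same
for
\begin{equation}\label{F-0.2}
t\mapsto\chi(X_1+\sqrt t\,S_1,\dots,X_n+\sqrt t\,S_n)
\end{equation}
with any $n\ge2$ (Corollary \ref{C-5.1}). For $n=1$ the function \eqref{F-0.2} is
continuous.

Biane, Capitaine and Guionnet \cite{BCG} proved $\chi\le\chi^*$. The equality
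$-\chi_\orb=i^*$ has been verified for classes of pairs of projections, see
\cite{CK,IU,Ha}. The work closest to ours is the recent example of OpenAI \cite{OAI},
analyzed further by Jekel \cite{Je}, in which $-\infty<\chi<\chi^*$ for a very large
number of variables. That example leaves open the possibility that the de Bruijn identity
holds with a different integrand, for instance one defined by matrix models. The
discontinuity excludes every such repair.

The proof has two parts. The first is the inequality
\begin{equation}\label{F-0.3}
-\chi_\orb(X,Y)\le\varphi(X,Y)
\end{equation}
for pairs with finite-dimensional approximants, where $\varphi$ is the liberation Fisher
information (Theorem \ref{T-2.1}). Hiai and Ueda \cite{HU} proved such an inequality for
two projections. We obtain \eqref{F-0.3} by a penalized minimization, at whose minimum
a free version of the Bakry--\'Emery computation \cite{BE,OV} can be justified.

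The second part concerns a symmetry $X\in M_K(L(\mathrm{SL}_3(\bZ)))$ observed in the
presence of noise. Property (T) implies that the algebra generated by the observation
sees either very little of $X$ or nearly all of it. In the first case \eqref{F-0.3}
produces many microstates. In the second case every microstate carries a structure with
few parameters, so there are few microstates. Both cases occur, and the entropy has to
jump between them. Our cumulant estimate (Proposition \ref{P-3.2}) is an operator-valued
variant of one in \cite{OAI,Je}. The detection of hidden structure by a supremum and a net
argument is also used there, and goes back to \cite{V3}. Our use of the basic
construction follows Popa's intertwining technique \cite{Po}. The guiding picture is that
of first-order transitions in statistical inference \cite{ZK}.

\section{Preliminaries}

\subsection{Notations}
All random variables are bounded elements of tracial $W^*$-probability spaces
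$(M,\tau)$. We write $\|x\|$ for the operator norm, $\|x\|_2=\tau(x^*x)^{1/2}$, and $E_P$
for the trace-preserving conditional expectation onto $P$. On $M_N=M_N(\bC)$ we use the
normalized trace $\tr_N$, and $\gamma_N$ is the Haar probability measure on $\U(N)$.
``Finite-dimensional approximants'' is abbreviated to f.d.a. Semicircular and circular
elements have $\|\cdot\|_2$-norm one. They, and the free unitary Brownian motion $v(t)$,
are always taken free from the variables introduced before them. We often use that
\begin{equation}\label{F-1.1}
E_{W^*(P,C)}(x)=E_P(x)\quad\text{if $C$ is free from $W^*(P,x)$}.
\end{equation}

\subsection{Orbital microstates}
Let $X,Y$ be self-adjoint. Choose self-adjoint $\xi_N,\eta_N\in M_N$ converging in moments
to $X$ and to $Y$, with spectra contained in those of $X$ and of $Y$. Let
$\Gamma(X,Y;N,m)$ be the set of $U\in\U(N)$ for which the mixed moments of
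$(\xi_N,U\eta_NU^*)$ of degree at most $m$ are within $1/m$ of those of $(X,Y)$. Then
$$
\chi_\orb(X,Y)=\lim_{m\to\infty}\limsup_{N\to\infty}
\frac1{N^2}\log\gamma_N(\Gamma(X,Y;N,m)).
$$
We put $H=-\chi_\orb\ge0$. The following facts are in
\cite[\S2 and Proposition 6.3]{HMU}.

\begin{lemma}\label{L-1.1}
\begin{itemize}
\item[(1)] $\chi(X_1,\dots,X_n)=\chi_\orb(X_1,\dots,X_n)+\sum_i\chi(X_i)$, and a variable
that is free from the others can be deleted from $\chi_\orb$.
\item[(2)] $H(X,Y)$ depends only on $W^*(X)$ and $W^*(Y)$, and it is lower semicontinuous
in the joint distribution.
\item[(3)] If $(X,Y)$ has f.d.a., then $H(X,v(t)Yv(t)^*)<\infty$ for every $t>0$.
\end{itemize}
\end{lemma}

\subsection{Conjugate variables}
For $T=\sum p\otimes q$ put $T\#h=\sum phq$. Tensors are multiplied by composing these
maps, that is, in $M\otimes M^{\mathrm{op}}$, and we write $\bt=\tau\otimes\tau$.
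Derivations are defined on formal polynomials, which are evaluated at the given variables
before a trace or a norm is taken. A derivation $\partial$ with values in tensors has the
\emph{conjugate variable} $\xi$ if $\xi$ lies in the $L^2$-closure of the polynomials and
$\tau(\xi f)=\bt(\partial f)$ for all $f$. Applying this identity to $pfq$ gives
\begin{equation}\label{F-1.2}
\begin{gathered}
\bt((\partial f)T)=\tau(f\,\dv T),\quad\text{where}\\
\dv(p\otimes q)=q\xi p-q\,(\tau\otimes\id)(\partial p)-(\id\otimes\tau)(\partial q)\,p.
\end{gathered}
\end{equation}
If $\partial$ is extended by zero to further variables that are free from the given ones,
its conjugate variable does not change. This is checked on alternating centered words,
see \cite{V5,V6}. The inner derivation $f\mapsto i(1\otimes f-f\otimes1)$ has conjugate
variable $0$.

On $\bC\<x,y\>$ define $\delta x=0$ and $\delta y=i(1\otimes y-y\otimes1)$. The conjugate
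variable $j$ of $\delta$ at $(X,Y)$ is self-adjoint. Up to a constant of modulus one it is
Voiculescu's liberation gradient. The \emph{liberation Fisher information} is
$$
\varphi(X,Y)=\|j\|_2^2=\sup_{f=f^*}\bigl(2\bt(\delta f)-\tau(f^2)\bigr),
$$
with the value $\infty$ if $j$ does not exist. It is lower semicontinuous in the joint
distribution.

\subsection{Technical lemmas}
Let $U_N(t)$ be Brownian motion on $\U(N)$ started at $1$, with generator $\Delta/2N^2$
for the Riemannian metric given by $\|\cdot\|_2$. We use the following known results.

\begin{lemma}\label{L-1.2}
\begin{itemize}
\item[(1)] {\rm(\cite{MM})} If $f:\U(N)\to\mathbb R$ is $\ell$-Lipschitz for
$\|\cdot\|_2$, then $\gamma_N(f\ge\int f\,d\gamma_N+s)\le\exp(-N^2s^2/12\ell^2)$ for $s>0$.
\item[(2)] {\rm(\cite{BE})} Let $U$ be a random unitary, independent of $U_N(t)$, whose law
is invariant under scalar multiplication. The entropy of $U_N(t)U$ relative to $\gamma_N$
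is at most $e^{-t/2}$ times that of $U$.
\item[(3)] {\rm(\cite{LY})} The density $p_t$ of $U_N(t)$ satisfies
$\int\|\nabla\log p_t\|_2^2\,p_t\,d\gamma_N\le N^4/t$.
\item[(4)] {\rm(\cite{Bi,V-IMRN})} $U_N(t)$ converges in moments to $v(t)$, in probability.
A uniformly bounded matrix conjugated by a Haar unitary is asymptotically free, in
probability, from any independent uniformly bounded tuple. In particular this applies to
$U_N(t)$.
\end{itemize}
\end{lemma}

Here (2) comes from the Ricci curvature $N/2$ of $\mathrm{SU}(N)$ in the Hilbert--Schmidt
metric, and (3) is the integrated Li--Yau inequality.

We also need the $S$-transform \cite{VDN}. If a unitary has moments $m_k$ with $m_1\ne0$,
then $\psi(\zeta)=\sum_{k\ge1}m_k\zeta^k$ satisfies $\psi=\zeta F(\psi)$ with
$F(z)=(1+z)/S(z)$. The $S$-transform is multiplicative for products of free unitaries, and
that of $v(t)$ is $S_t(z)=e^{t(z+1/2)}$ \cite{Bi}. Rouch\'e's theorem gives the following.
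\begin{itemize}
\item[(R)] If $F$ is holomorphic and $|F|\le A$ on $|z|\le1/t$, then $\psi=\zeta F(\psi)$
has a holomorphic solution on $|\zeta|<1/(At)$ with $\psi(0)=0$ and $|\psi|<1/t$.
\end{itemize}

On $\bC[v,v^{-1}]$ define derivations by $dv=i(1\otimes v)$ and $d'v=i(v\otimes1)$.

\begin{lemma}\label{L-1.3}
At $v=v(t)$, $t>0$, the derivations $d$ and $d'$ have the same conjugate variable $J_t$,
and $\|J_t\|_2^2\le1/t$. For large $t$,
$$
\|J_t-ie^{-t/2}(v^*-v)\|_2\le144\,te^{-t}.
$$
\end{lemma}

\begin{proof}
The difference $d-d'$ is the inner derivation, so it is enough to treat $d$. For $f=f^*$
the vector field $U\mapsto if(U)U$ on $\U(N)$ has divergence
$N^2(\tr_N\otimes\tr_N)(df)$. Integrating by parts against $p_t$ and using Lemma
\ref{L-1.2}\,(3),(4), we get $|\bt(df)|\le t^{-1/2}\|f\|_2$. This proves the first
assertion.

By (R) with $A=6e^{-t/2}$, the moments of $v(t)$ satisfy
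$|m_k|\le t^{-1}(6te^{-t/2})^k$ for $t\ge1$. They are real, and for large $t$ we have
$J_t=i\sum_{k\ge1}m_k(v^{-k}-v^k)$. Indeed, both sides are self-adjoint with trace zero,
and both give $i\sum_{l=1}^km_lm_{k-l}$ when paired with $v^k$, $k\ge1$. Summing over
$k\ge2$ gives the estimate.
\end{proof}

The next lemma manufactures strong multiplicative noise out of additive noise.

\begin{lemma}\label{L-1.4}
There is a constant $C_0$ with the following property for all large $t$. Let $X\in M_0$ be
unitary, let $c$ be circular and free from $M_0$, and put $\beta=C_0te^{-t/2}$. Then there
are unitaries $h,w$, jointly free from $W^*(M_0,c)$, and a unitary
$Y\in W^*(\beta X+c,h,w)$ such that $YX^*$ is free from $M_0$ and distributed as $v(t)$.
\end{lemma}

\begin{proof}
Let $h$ be a free Haar unitary and put $Y_1=\exp\bigl(i\,\mathrm{Im}((\beta X+c)h^*)\bigr)h$.
The Haar unitary $u=hX^*$, the circular element $ch^*$ and the algebra $M_0$ are free. With
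$T=\mathrm{Im}(ch^*)$ we have
$$
Y_1X^*=\exp\bigl(iT+\tfrac\beta2(u^*-u)\bigr)u .
$$
The $k$th moment $m_k(\beta)$ of the right-hand side is an entire function of $\beta$,
bounded by $e^{k|\beta|}$. Since $u$ can be multiplied by any phase without changing the
distribution, $m_k$ vanishes to order $k$ at $0$. Hence $|m_k(\beta)|\le(e\beta)^k$ for
$0<\beta\le1$. Moreover
$$
m_1'(0)=\frac12\int_0^1\tau(e^{isT})\tau(e^{i(1-s)T})\,ds>0,
$$
because $T$ is symmetric and $\|T\|=\sqrt2<\pi/2$.

Thus, for small $\beta$, the functions $\zeta\mapsto\sum_km_k(\beta)(\zeta/\beta)^k$ are
uniformly bounded near $0$, and their derivatives at $0$ are bounded away from zero. So they
can be inverted on a fixed disc. On that disc the $S$-transform of $Y_1X^*$ satisfies
$|S|\le C/\beta$ with an absolute constant $C$.

Take $C_0=6C$. For large $t$ the function $F(z)=(1+z)S(z)/S_t(z)$ is bounded by $1/t$ on
$|z|\le1/t$. By (R) we obtain $\psi$ on the unit disc with $\mathrm{Re}(1+2\psi)>0$. By
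Herglotz's theorem $\psi$ is the moment series of a unitary $w$, whose $S$-transform is
$S_t/S$. Choose $w$ free from everything else and put $Y=wY_1$.
\end{proof}

\section{A logarithmic Sobolev inequality for $\chi_\orb$}

This section provides the lower bound for $\chi_\orb$.

\begin{thm}\label{T-2.1}
If $(X,Y)$ has f.d.a., then $-\chi_\orb(X,Y)\le\varphi(X,Y)$.
\end{thm}

We regard $H$ and $\varphi$ as functions on the compact set $\mathcal T$ of all tracial
joint distributions with two fixed marginals. Let $\nu\in\mathcal T$ be the distribution of
$(X,Y)$. We vary it in two ways. First, $\nu_t$ denotes the distribution of $(X,Y_t)$, where
$Y_t=v(t)Yv(t)^*$. Second, for a self-adjoint polynomial $b$ and real $s$, $\nu^s$ denotes
that of $(X,Y^s)$, where $Y^s=gYg^*$ and $g=e^{isb(X,Y)}$. If $\delta p=\sum p'\otimes p''$,
put $\cD p=\sum p''p'$. Then
\begin{equation}\label{F-2.1}
\nu^s(p)=\nu(p)+s\,\tau(b\,\cD p)+O(s^2),\qquad
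\nu_t(p)=\nu(p)+\frac t2\,\bt(\delta\cD p)+o(t),
\end{equation}
the latter by the free It\^o formula, see \cite{Bi,V6}. We also write
$$
\nabla b=\delta b+i(b\otimes1-1\otimes b).
$$

\begin{lemma}\label{L-2.2}
Suppose that $H(\nu)$ and $\varphi(\nu)$ are finite. Then
\begin{itemize}
\item[(1)] $H(\nu_t)\le e^{-t/2}H(\nu)$,
\item[(2)] $H(\nu^s)\le H(\nu)-s\,\tau(jb)+O(s^2)$,
\item[(3)] $\varphi(\nu^s)\le\varphi(\nu)-2s\,\mathrm{Re}\,\tau(j\,\dv\nabla b)+O(s^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1)\enspace Choose $N_m\to\infty$ so that $\Gamma_m=\Gamma(X,Y;N_m,m)$ satisfies
$-N_m^{-2}\log\gamma_{N_m}(\Gamma_m)\to H(\nu)$. Let $U$ be uniformly distributed on
$\Gamma_m$, and let $\rho_m$ be the law of $U_{N_m}(t)U$. By Lemma \ref{L-1.2}\,(2) its
relative entropy is at most $-e^{-t/2}\log\gamma_{N_m}(\Gamma_m)$. For fixed $l$, Lemma
\ref{L-1.2}\,(4) shows that $\Gamma'=\Gamma(X,Y_t;N_m,l)$ has $\rho_m$-measure tending to
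$1$. The relative entropy is at least $-\rho_m(\Gamma')\log\gamma_{N_m}(\Gamma')-\log2$, and
(1) follows.

(2)\enspace Work in the Banach algebra of non-commutative power series that converge
absolutely at some radius larger than $\|X\|$ and $\|Y\|$, and in its projective tensor
square. Define a tensor $\Theta_s$ by $\Theta_s\#h=ghg^*-i(\delta g\#h)g^*$. Then
$$
\Theta_s=1\otimes1+s\nabla b+O(s^2).
$$
Consider the map $U\mapsto e^{isb(\xi_N,U\eta_NU^*)}U$ of $\U(N)$. It is injective for $|s|$
small, independently of $N$, because the exponential factor is $O(|s|)$-Lipschitz in operator
norm. If tangent vectors at $U$ are written as $ihU$, its differential is
$h\mapsto\Theta_s\#h$. Its Jacobian is therefore
$$
\exp\bigl(N^2\bigl(s\,(\tr_N\otimes\tr_N)(\delta b)+O(s^2)\bigr)\bigr),
$$
uniformly in $N$ and $U$. Given $l$, it maps $\Gamma(X,Y;N,m)$ into $\Gamma(X,Y^s;N,l)$ once
$m$ is large. Since $\bt(\delta b)=\tau(jb)$, this gives (2).

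(3)\enspace For a polynomial $f$ the chain rule reads
$\delta[f(x,gyg^*)]=(\delta f)(x,gyg^*)\,\Theta_s$. Formula \eqref{F-1.2} extends by
continuity to the above Banach algebras, on which $\dv$ is a bounded map into $L^2$. Thus
$$
\bt\bigl((\delta f)(X,Y^s)\bigr)=\tau\bigl(f(X,Y^s)\,\dv\,\Theta_s^{-1}\bigr).
$$
Hence $\varphi(\nu^s)\le\|\dv\,\Theta_s^{-1}\|_2^2$, and
$\dv\,\Theta_s^{-1}=j-s\,\dv\nabla b+O(s^2)$.
\end{proof}

Next we show that the rate at which $\varphi$ decreases controls two derivatives of $j$.

\begin{lemma}\label{L-2.3}
Suppose $\varphi(\nu)<\infty$ and $t>0$. Then $\varphi(\nu_t)\le\varphi(\nu)$. Put
$\cE_t=t+(\varphi(\nu)-\varphi(\nu_t))/t$. There are self-adjoint polynomials $a_t,b_t$ such
that, at $(X,Y)$,
$$
\|a_t-j\|_2^2,\ \|b_t-j\|_2^2\le t\cE_t,\qquad
\|\delta a_t\|_2^2,\ \|\nabla b_t\|_2^2\le\cE_t .
$$
\end{lemma}

\begin{proof}
Write $v=v(t)$, $M=W^*(X,Y)$ and $P=W^*(X,Y_t)$. Extend $\delta$ to polynomials in
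$x,y,v,v^*$ in two ways, by $\delta_0v=0$ and by $\delta_1v=i(1\otimes v-v\otimes1)$. By
\S1.3 both extensions have conjugate variable $j$. Extend $d$ and $d'$ by zero on $x,y$. For a
polynomial $f$ put $F=f(x,vyv^*)$ and $F'=v^*Fv$. The Leibniz rule gives
\begin{equation}\label{F-2.2}
\delta_1F=dF=(\delta f)(x,vyv^*),\qquad
\delta_0F'+i(F'\otimes1-1\otimes F')=d'F'.
\end{equation}
Moreover, if $dF=\sum p\otimes q$, then $\delta_0F'=\sum v^*pv\otimes v^*qv$. So
$\bt((\delta f)(X,Y_t))$ equals both $\tau(jF)$ and $\tau(jF')$. In other words, the
conjugate variable at $(X,Y_t)$ is
$$
j_t=E_P(j)=E_P(vjv^*).
$$
In particular $\varphi(\nu_t)\le\varphi(\nu)$. Choose $f=f^*$ with $\|F-j_t\|_2\le t$. By
Pythagoras' theorem,
$$
\|F-j\|_2^2\le t\cE_t,\qquad\|F'-j\|_2^2=\|F-vjv^*\|_2^2\le t\cE_t.
$$
By freeness, $E_M(F)$ and $E_M(F')$ are values of self-adjoint polynomials $a_t$ and $b_t$.
These satisfy the first pair of inequalities.

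Let $T=\sum p\otimes q$ with $p,q\in\bC\<x,y\>$. The element $\dv T\in L^2(M)$ is the same for
$\delta$, $\delta_0$ and $\delta_1$. For $d$ and $d'$ the corresponding element is
$R=\sum qJ_tp$. By \eqref{F-1.2} and \eqref{F-2.2},
$$
\bt((\delta a_t)T)=\tau(F\,\dv T)=\bt((\delta_1F)T)=\tau(FR),
$$
and in the same way $\bt((\nabla b_t)T)=\bt((d'F')T)=\tau(F'R)$. Since $J_t$ is centered and
free from $M$, the element $R$ is orthogonal to $L^2(M)$, and
$\|R\|_2=\|J_t\|_2\|T\|_2\le t^{-1/2}\|T\|_2$. So we may replace $F,F'$ by $F-j,F'-j$, and both
quantities are at most $\cE_t^{1/2}\|T\|_2$ in absolute value. As $T$ is arbitrary, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2.1}]
Let $\mu\in\mathcal T$ have f.d.a., with $\varphi(\mu)<\infty$. For $l\in\bN$ put
$\cV(\nu)=l\sum_p|\nu(p)-\mu(p)|^2$, where $p$ runs over the monomials of degree at most $l$.
Choose $t_0>0$ with $\cV(\mu_{t_0})\le1/l$. By Lemma \ref{L-1.1}\,(3) there is $\sigma>0$ with
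$\sigma H(\mu_{t_0})\le1/l$. The lower semicontinuous function $\sigma H+\varphi+\cV$ attains
its minimum on $\mathcal T$ at some $\nu$. Comparison with $\mu_{t_0}$ gives
\begin{equation}\label{F-2.3}
\sigma H(\nu)+\varphi(\nu)+\cV(\nu)\le\varphi(\mu)+2/l.
\end{equation}

We claim that $H(\nu)\le\varphi(\nu)$. By \eqref{F-2.1} there is a self-adjoint polynomial $G$
such that
$$
\cV(\nu^s)=\cV(\nu)+s\,\tau(Gb)+O(s^2),\qquad\cV(\nu_t)=\cV(\nu)+\frac t2\tau(Gj)+o(t).
$$
Comparing $\nu$ with $\nu_t$ and using Lemma \ref{L-2.2}\,(1), we get
\begin{equation}\label{F-2.4}
\cE:=\limsup_{t\searrow0}\cE_t\le\tfrac12\bigl(\tau(Gj)-\sigma H(\nu)\bigr)<\infty.
\end{equation}
Hence $a_t\to j$ and $b_t\to j$ in $L^2$. For every self-adjoint polynomial $b$ it follows that
$$
|\tau(j\,\dv\nabla b)|=\lim_{t\searrow0}|\bt((\delta a_t)\nabla b)|\le\cE^{1/2}\|\nabla b\|_2 .
$$
Comparing $\nu$ with $\nu^s$ as $s\nearrow0$ and using Lemma \ref{L-2.2}\,(2),(3), we therefore
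get
$$
\tau(Gb)\le\sigma\tau(jb)+2\cE^{1/2}\|\nabla b\|_2 .
$$
Take $b=b_t$ and let $t\searrow0$. This gives $\tau(Gj)\le\sigma\varphi(\nu)+2\cE$, which
together with \eqref{F-2.4} proves the claim.

By the claim and \eqref{F-2.3}, both $H(\nu)$ and $\cV(\nu)$ are at most $\varphi(\mu)+2/l$. The
bound on $\cV$ forces $\nu\to\mu$ as $l\to\infty$. The lower semicontinuity of $H$ now gives
$H(\mu)\le\varphi(\mu)$.
\end{proof}

\section{A symmetry built from a Kazhdan group}

Let $G=\mathrm{SL}_3(\bZ)$, with canonical unitaries $u_g\in L(G)$. The group is ICC and
residually finite, so $L(G)$ is a II$_1$ factor whose generators have f.d.a. By property (T)
\cite{BHV} there are a symmetric generating set $\{s_1,\dots,s_r\}$ containing $1$ and a number
$\kappa_0\in(0,1)$ such that
$$
\Bigl\|\frac1r\sum_i\pi(s_i)-\Pi\Bigr\|\le\kappa_0
$$
for every unitary representation $\pi$. Here and below $\Pi$ is the projection onto the
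$\pi$-invariant vectors. Fix an integer $n_0>(r/\kappa_0)^4$. For a large integer $L$ put
$$
n=n_0^L,\qquad K=n^2,\qquad\eps=2\kappa_0^L .
$$
Let $Q=M_K\otimes L(G)$, with matrix units $e_{ab}$. Put $e_a=e_{aa}$, and let $D$ be the span
of the $e_a$.

\begin{lemma}\label{L-3.1}
For large $L$ there is a self-adjoint unitary
$$
X=K^{-1/2}\sum_{a,b=1}^K\omega_{ab}\,e_{ab}u_{g_{ab}}\in Q,
$$
where $|\omega_{ab}|=1$, $\omega_{aa}=1$, $g_{aa}=1$, each $g_{ab}$ is a product of $L$
generators, and
\begin{equation}\label{F-3.1}
\bigl\|K^{-1}[\pi(g_{ab})-\Pi]_{a,b=1}^K\bigr\|\le\eps
\quad\text{for every unitary representation $\pi$ of $G$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the law of a product of $L$ independent uniformly chosen generators, so that
$\|\pi(\mu)-\Pi\|\le\kappa_0^L$. Choose $h_{jl}$, $1\le j<l\le n$, independently with law $\mu$.
Put $h_{lj}=h_{jl}^{-1}$ and $h_{jj}=1$. Up to a diagonal term of norm at most $2/n$,
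$$
n^{-1}[\pi(h_{jl})-\pi(\mu)]_{j,l}=\sum_{g\in\mathrm{supp}\,\mu}A_g\otimes\pi(g).
$$
Here the scalar matrices $A_g$ do not depend on $\pi$ and have zero diagonal. The entries of
$A_g$ are centered, bounded by $1/n$, and independent for different unordered pairs. Hence
$\mathbb E\,\Tr((A_g^*A_g)^2)\le2/n$, and some choice satisfies
$\sum_g\|A_g\|\le r^L(2/n)^{1/4}$. For large $L$ this is at most $\kappa_0^L-2/n$.

Now identify the index set with $\bZ_n^2$. For $a=(i,j)$ and $b=(k,l)$ put $g_{ab}=h_{jl}$ and
$\omega_{ab}=\zeta^{il-kj}$, where $\zeta$ is a primitive $n$th root of unity. The matrix in
\eqref{F-3.1} is the tensor product of $n^{-1}[\pi(h_{jl})-\Pi]$ with a rank one projection, so
\eqref{F-3.1} holds. Clearly $X=X^*$. In the entry of $X^2$ at $((i,j),(i',j'))$, summation over
$k$ forces $j=j'$. The group elements then cancel, and summation over $l$ forces $i=i'$. So
$X^2=1$.
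\end{proof}

We first show that strong additive noise hides $X$.

\begin{prop}\label{P-3.2}
Let $Z=\sqrt\lambda\,X+S$ with $S$ semicircular. If $512\lambda K\eps\le1$, then
$$
\|E_{W^*(D,Z)}(X)\|_2^2\le512\,\eps .
$$
\end{prop}

\begin{proof}
For a sequence of indices $\mathbf c=(c_0,\dots,c_k)$, $k\ge0$, and a monomial $f$ in $Z$ with
coefficients in $D$, put
$$
\ell_{\mathbf c}(f)=\sum_{f=f_0Zf_1\cdots Zf_k}\ \prod_{i=0}^kK\tau(e_{c_i}f_i),
$$
and extend linearly. In the Fock space decomposition
$L^2(Q*W^*(S))=\bigoplus_{k\ge0}L^2(Q)^{\otimes(k+1)}$, Wick's formula gives
$\sum E_Q(f_0)\otimes\dots\otimes E_Q(f_k)$ for the $k$th component of $f$. Bessel's inequality
for the orthonormal vectors $K^{(k+1)/2}e_{c_0}\otimes\dots\otimes e_{c_k}$ yields
\begin{equation}\label{F-3.2}
\sum_{\mathbf c}K^{-(k+1)}|\ell_{\mathbf c}(f)|^2\le\|f\|_2^2 .
\end{equation}

The element $S$ is free from $Q$ with amalgamation over $D$ \cite{NSS}, so mixed $D$-valued free
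cumulants of $X$ and $S$ vanish. Expand $E_D(Xf)$ by the moment-cumulant formula \cite{Sp},
according to the block containing the first letter. We obtain
$$
\tau(Xf)=\sum_{\mathbf c}\lambda^{k/2}\,r_{\mathbf c}\,\ell_{\mathbf c}(f),\qquad
r_{\mathbf c}=\tau\bigl(\kappa^D_{k+1}(e_{c_k}Xe_{c_0},e_{c_0}Xe_{c_1},\dots,e_{c_{k-1}}Xe_{c_k})\bigr).
$$
By M\"obius inversion the cumulant is a combination of at most $4^{k+1}$ nested expectations,
with coefficients bounded by $4^{k+1}$. Each nested expectation is $e_{c_k}$ times a scalar of
modulus at most $K^{-(k+1)/2}$. It vanishes unless
$g_{c_kc_0}g_{c_0c_1}\cdots g_{c_{k-1}c_k}=1$. So $|r_{\mathbf c}|^2\le256^{k+1}K^{-(k+3)}$.

The number of $\mathbf c$ of length $k+1$ with trivial product is $K\tau(A^{k+1})$, where
$A=\sum e_{ab}u_{g_{ab}}$. By \eqref{F-3.1} for the regular representation, $\|A\|\le K\eps$. The
Cauchy--Schwarz inequality and \eqref{F-3.2} now give
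$$
|\tau(Xf)|^2\le\|f\|_2^2\sum_{k\ge0}\lambda^k\,256^{k+1}K^{-1}(K\eps)^{k+1}\le512\,\eps\|f\|_2^2 .
\qedhere
$$
\end{proof}

We next measure how well an operator correlates with operators of the same shape as $X$. Fix
$k\in\bN$, and fix a word of length $L$ in the generators for each $g_{ab}$. For a tuple
$\theta=(\theta_1,\dots,\theta_r)$, let $\theta_{ab}$ be that word evaluated at $\theta$.

\begin{definition}\label{D-3.3}
Let $M$ be a tracial von Neumann algebra with a given partition of unity $e_1,\dots,e_K$. For
$x_a,y_a\in M_{1,k}(e_aMe_1)$ and $\theta_i\in M_k(e_1Me_1)$ put
$$
B(x,\theta,y)=K^{-1/2}\sum_{a,b}\omega_{ab}\,x_a\theta_{ab}y_b^* .
$$
For $Y\in M$, let $\Psi(Y;M)$ be the supremum of $|\tau(Y^*B(x,\theta,y))|$ over all choices in
which every $x_a,y_a,\theta_i$ is a contraction.
\end{definition}

Write $\<x,y\>=\sum_a\tau(x_ay_a^*)$ and $\|x\|_2^2=\<x,x\>$. The summands of $B$ are orthogonal,
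so for contractions
\begin{equation}\label{F-3.3}
\|B(x,\theta,y)\|_2\le\min\{\|x\|_2,\|y\|_2\}\le1 .
\end{equation}
Thus $\Psi$ is a seminorm dominated by $\|\cdot\|_2$. It increases with $M$. Since contractions in
a tracial ultraproduct lift to contractions, we also have
\begin{equation}\label{F-3.4}
\Psi\bigl((Y_N);\textstyle\prod_{\mathcal U}M_N\bigr)\le\lim_{\mathcal U}\Psi(Y_N;M_N).
\end{equation}

\begin{lemma}\label{L-3.4}
Put $c_1=1/2000$. There is a constant $C_1\ge10$, independent of $k$ and $L$, such that the
following holds with $s_0=C_1k\sqrt{L/K}$. Let $e_1,\dots,e_K\in M_N$ be a partition of unity with
ranks at most $2N/K$. Let $Y:\U(N)\to M_N$ be $6$-Lipschitz for $\|\cdot\|_2$, with
$\|Y(U)\|_2\le3$ and $\|\int Y\,d\gamma_N\|_2\le2K^{-1/2}$. Then
$$
\gamma_N\{U:\Psi(Y(U);M_N)\ge s\}\le e^{-c_1N^2s^2}\qquad(s\ge s_0).
$$
\end{lemma}

\begin{proof}
The triples $(x,\theta,y)$ form the unit ball of a normed space of real dimension at most
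$8(r+2)k^2N^2/K$. Take a net of mesh $K^{-1/2}/(L+2)$. Since $\log K=O(L)$, it can be chosen with
at most $\exp(Ck^2LN^2/K)$ points. Passing to the net changes $B$ by at most $K^{-1/2}$ in
$\|\cdot\|_2$. Phases can be absorbed in $x$, so $\Psi$ is a supremum of real parts.

If $\Psi(Y(U);M_N)\ge s\ge10K^{-1/2}$, then $\mathrm{Re}\,\tr_N(Y(U)^*B)$ exceeds its mean by
$s/2$ for some $B$ coming from the net. For each $B$ this has probability at most
$\exp(-N^2s^2/1728)$, by Lemma \ref{L-1.2}\,(1). Sum over the net and take $C_1$ large.
\end{proof}

Property (T) now shows that an algebra which sees a fixed fraction of $X$ recovers nearly all of it.

\begin{prop}\label{P-3.5}
Let $Q\subset M$ with $Q'\cap M=\bC$. Let $P\subset M$ be a subfactor containing $D$ and an element
$$
Y=\sqrt\lambda\,X+R,\qquad\Psi(R;M)\le\eta\sqrt\lambda .
$$
Suppose that $\|E_P(X)\|_2^2\ge q_0$, $k\ge2/q_0$ and $\eps\le q_0/12$. Then
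$$
\Psi(Y;P)\ge\Bigl(1-\eta-\frac8{q_0}\bigl(\eps+\sqrt{2\eta}\,\bigr)\Bigr)\sqrt\lambda .
$$
\end{prop}

\begin{proof}
We first construct a representation of $G$ over $P$. Let $\<M,e\>$ be the basic construction for
$P\subset M$, with Jones projection $e$ and canonical trace $\Tr$. It is a factor, and $e$ commutes
with $D$. Put $X_{ab}=e_aXe_b$. On the $D$-central vectors of $L^2(\<M,e\>)$ consider
$$
\Phi(\zeta)=\sum_{a,b}X_{ab}\,\zeta\,X_{ab}^* .
$$
The matrix units identify this space with $K$ copies of $e_1L^2(\<M,e\>)e_1$. Then $\Phi$ becomes
$K^{-1}[\pi(g_{ab})]$ with $\pi(g)=\mathrm{Ad}\,u_g$, and $K^{-1}[\Pi]$ is the projection onto the
$Q$-central vectors.

Let $T$ be the image of $e$ under this projection. It lies in the closed convex hull of the
conjugates of $e$ by unitaries of $Q$, so $0\le T\le1$ and $\Tr(T)\le1$. By \eqref{F-3.1},
$\|\Phi(e)-T\|_{2,\Tr}\le\eps$. Since $\Tr(\Phi(e)e)=\|E_P(X)\|_2^2$, we get
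$\Tr(T^2)=\Tr(Te)\ge q_0-\eps$. The projection $p=1_{(1/k,1]}(T)$ commutes with $Q$. It satisfies
$\Tr(p)\le k$ and $\Tr(Tpe)=\Tr(T^2p)\ge q_0-\eps-1/k$. Consequently
\begin{equation}\label{F-3.5}
|\Tr(\Phi(e)pe)|\ge q_0-2\eps-1/k .
\end{equation}

As $\Tr(pe_1)\le k/K=k\Tr(ee_1)$, there is $W\in M_{k,1}(\<M,e\>)$ with $W^*W=pe_1$ and
$WW^*\le1_k\otimes ee_1$. Define contractions $\theta(g)\in M_k(e_1Pe_1)$ and
$x_a\in M_{1,k}(e_aPe_1)$ by
$$
\theta(g)e=Wu_gW^*,\qquad x_ae=e\,e_{a1}W^* .
$$
Then $\theta$ is a unitary representation of $G$ under the projection $\theta(1)$, and
$x_a\theta(1)=x_a$. We use $\theta_i=\theta(s_i)$ in Definition \ref{D-3.3}, so that
$\theta_{ab}=\theta(g_{ab})$. We have $B(x,\theta,x)e=eXpe$. Hence
$\tau(XB(x,\theta,x))=\Tr(\Phi(e)pe)$.

Next we find an exact intertwiner. For $Z\in M$ define a tuple $\Lambda(Z)$ by
$$
\Lambda(Z)_a=K^{-1/2}\sum_b\overline{\omega_{ab}}\,e_aZx_b\theta_{ab}^*,
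\quad\text{so that}\quad\<\Lambda(Z),w\>=\tau(ZB(w,\theta,x)^*).
$$
The tuple $y=\Lambda(X)$ consists of the contractions
$y_a=K^{-1}\sum_be_{ab}u_{g_{ab}}x_b\theta(g_{ab})^*$. By \eqref{F-3.5},
$\|y\|_2\ge|\<y,x\>|\ge q_0-2\eps-1/k$.

Apply \eqref{F-3.1} to the representation $\zeta\mapsto u_g\zeta\theta(g)^*$ on
$M_{1,k}(L^2(e_1Me_1))\theta(1)$ and to the vector $(e_{1b}x_b)_b$. We obtain contractions
$z_a=e_{a1}z_1$ with $u_gz_1=z_1\theta(g)$ for all $g$ and $\|y-z\|_2\le\eps$. The element
$z_1z_1^*$ commutes with $e_1Qe_1$, so it equals $\alpha^2e_1$, where
$$
\alpha=\|z\|_2\ge q_0-3\eps-1/k\ge q_0/4 .
$$
Thus $w=z/\alpha$ consists of contractions, and $B(w,\theta,w)=X$.

Finally we show that $w$ nearly has entries in $P$. The entries of
$\Lambda(Y)=\sqrt\lambda\,y+\Lambda(R)$ lie in $P$. Put $y'=y-E_P(y)$, whose components have norm at
most $2$. Then
$$
\sqrt\lambda\,\|y'\|_2^2=|\<\Lambda(R),y'\>|\le2\Psi(R;M)\le2\eta\sqrt\lambda .
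$$
Hence $\|w-E_P(w)\|_2\le\frac4{q_0}(\eps+\sqrt{2\eta})$. By \eqref{F-3.3}, the element
$B=B(E_P(w),\theta,E_P(w))$ satisfies $\|B-X\|_2\le\frac8{q_0}(\eps+\sqrt{2\eta})$. It is admissible
for $\Psi(\,\cdot\,;P)$, and
$|\tau(Y^*B)|\ge\sqrt\lambda\,(1-\|B-X\|_2)-\eta\sqrt\lambda$.
\end{proof}

\section{Discontinuity of $\chi_\orb$}

The main result of the paper is the following.

\begin{thm}\label{T-4.1}
Let $0<\kappa<1$, and let $f$ denote either of the functions
\begin{itemize}
\item[(1)] $f(t)=\chi_\orb(X_1,v(t)X_2v(t)^*)$,
\item[(2)] $f(t)=\chi_\orb(X_1+\sqrt t\,S_1,X_2+\sqrt t\,S_2)$.
\end{itemize}
In each case there are a self-adjoint pair $(X_1,X_2)$ with f.d.a.\ and numbers $t_c,h>0$ such that
$f$ is finite on $(0,\infty)$ and
$$
\limsup_{t\nearrow t_c}f(t)\le-h,\qquad f(t_c)\ge-\kappa h .
$$
\end{thm}

We treat the two cases together. Choose $\lambda_1\in(0,1)$ small depending on $\kappa$, put
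$q_0=\lambda_1/4$ and $k=\lceil2/q_0\rceil$, and then take $L$ large. Time is parametrized by
$\lambda=e^{-t}$ in case (1) and by $\lambda=1/t$ in case (2). We restrict attention to
$$
\lambda\in I=[L^2/K,\ \lambda_1].
$$
Let $M_0=Q*W^*(S_1)$ and $F=\sum_aa\,e_a$. We now define the pair $(X_1,X_2)$, and for each
$\lambda\in I$ an inclusion $P\subset M$ and an element $Y\in P$.

\smallskip
\emph{Case} (1).\enspace Put
\begin{gather*}
X_1=F+\sum_ae_aS_1e_a,\qquad X_2=XX_1X,\\
M=M_0*W^*(v(t)),\qquad Y=v(t)X,\qquad P=W^*(X_1,YX_1Y^*).
\end{gather*}
The distribution of $X_1$ is an average of $K$ semicircle laws of radius $2K^{-1/2}$, centered at
$1,\dots,K$. So $\chi(X_1)$ is finite, and the $e_a$ are spectral projections of $X_1$.

To see that $Y\in P$, let $(p_i)$ be a finite partition of unity by spectral projections of $X_1$
refining $(e_a)$. Then $Y\sum_ip_iY^*p_i=\sum_i(Yp_iY^*)p_i$ belongs to $P$. In the corner $e_aMe_a$,
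the centered element $y_a=e_a(Y^*-E_D(Y^*))e_a$ is free from $e_aS_1e_a$ \cite{NSS}. Hence
$\|p_iy_ap_i\|_2=K\tau(p_i)\|y_a\|_2$ for $p_i\le e_a$. As the partition becomes fine,
$\sum_ip_iY^*p_i$ therefore tends to $E_D(Y^*)=\sqrt{\lambda/K}\,1$. So $Y\in P$.

\smallskip
\emph{Case} (2).\enspace Put $X_1=AF$ with a large number $A$, and $X_2=X$. Let
$$
M=M_0*W^*(S_2),\qquad Z=\sqrt\lambda\,X+S_2,\qquad P_0=W^*(X_1+\sqrt t\,S_1,Z).
$$
As $A\to\infty$, the spectrum of $X_1+\sqrt t\,S_1$ splits into $K$ clusters. Their spectral
projections $\hat e_a$ tend to $e_a$ in norm, uniformly for $\lambda\in I$. Fix $A$ so large that for
each $\lambda\in I$ there is a unitary $w\in M_0$ with $w\hat e_aw^*=e_a$ for all $a$ and
$\|w-1\|\le1/K$. Put $P=wP_0w^*$ and $Y=wZw^*$. Then
\begin{equation}\label{F-4.1}
\|Y-Z\|\le6/K,\qquad\bigl|\,\|E_P(X)\|_2-\|E_{P_0}(X)\|_2\bigr|\le2/K .
\end{equation}

\smallskip
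In both cases $(X_1,X_2)$ has f.d.a. The deformed pair has finite $\chi$ and finite $\chi_\orb$ for
every $t>0$. In case (1) this is Lemma \ref{L-1.1}. In case (2) it is the standard fact recalled in
\cite[\S6.2]{HMU}, together with Lemma \ref{L-1.1}\,(1). A pair with finite $\chi$ generates a factor
\cite{V3}, so $P$ is a factor. It contains $D$ and $Y$. Also $Q'\cap M=\bC$, because $Q$ is a II$_1$
factor and a free factor of $M$. Write
$$
q(\lambda)=\|E_P(X)\|_2^2,\qquad H(\lambda)=-f(t).
$$

\begin{lemma}\label{L-4.2}
If $\lambda_1$ is small enough and $L$ is then large enough, the following hold for all
$\lambda\in I$.
\begin{itemize}
\item[(a)] If $q(\lambda)<q_0$, then $H(\lambda)\le\kappa c_1\lambda/4$.
\item[(b)] If $q(\lambda)\ge q_0$, then $H(\lambda)\ge c_1\lambda/4$.
\item[(c)] $q(L^2/K)<q_0\le q(\lambda_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a)\enspace By Theorem \ref{T-2.1} it suffices to bound the conjugate variable $j$. In case (1),
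\eqref{F-2.2} gives $j=E_P(J_t)$. Since $v(t)=YX$ with $Y\in P$ unitary, we have
$\|E_P(v(t))\|_2^2=q(\lambda)$. Lemma \ref{L-1.3} yields
$$
\|j\|_2\le\sqrt\lambda\,\Bigl(2\sqrt{q(\lambda)}+144\sqrt\lambda\log(1/\lambda)\Bigr).
$$
In case (2) we use the pair $(X_1+\sqrt t\,S_1,Z)$, as Lemma \ref{L-1.1}\,(2) allows. The free
difference quotient in $Z$ has conjugate variable $\xi=E_{P_0}(S_2)=Z-\sqrt\lambda\,E_{P_0}(X)$
\cite{V5}. Applying \eqref{F-1.2} to $T=i(1\otimes Z-Z\otimes1)$ gives $j=i[Z,\xi]$. Since
$\|Z\|\le3$, we obtain
$$
\|j\|_2\le6\sqrt\lambda\,\bigl(\sqrt{q(\lambda)}+2/K\bigr).
$$
In both cases $\|j\|_2^2\le\kappa c_1\lambda/4$ when $q(\lambda)<q_0$, $\lambda_1$ is small and $L$ is
large.

(b)\enspace We first claim that $R=Y-\sqrt\lambda\,X$ satisfies $\Psi(R;M)\le2s_0$. Choose bounded
matrix approximants for a finite generating set of $M_0$. We arrange that they include a partition of
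unity approximating $(e_a)$ and contractions $X_N$ approximating $X$. Let $w_N$ approximate $v(t)$ in
case (1) and $S_2$ in case (2), with the same norm bound. For large $N$, Lemma \ref{L-3.4} applies to
$$
R_N(U)=(Uw_NU^*-\sqrt\lambda\,)X_N\quad\text{in case (1)},\qquad
R_N(U)=Uw_NU^*\quad\text{in case (2)}.
$$
Together with Lemma \ref{L-1.2}\,(4), it provides unitaries $U_N$ with $\Psi(R_N(U_N);M_N)<s_0$ for
which $U_Nw_NU_N^*$ is asymptotically free from the approximants of $M_0$. These matrices embed $M$ in
a matrix ultraproduct. The claim follows from \eqref{F-3.4} and, in case (2), from \eqref{F-4.1}.

We apply Proposition \ref{P-3.5} with $\eta=2s_0/\sqrt\lambda\le2C_1kL^{-1/2}$. For large $L$,
uniformly in $\lambda\in I$ with $q(\lambda)\ge q_0$, it gives
\begin{equation}\label{F-4.2}
\Psi(Y;P)>s:=\sqrt\lambda/2\ge s_0 .
\end{equation}

Now $H(\lambda)$ is the value of $H$ at a pair generating $P$. This pair is $(X_1,YX_1Y^*)$ in case
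(1), where we take $\eta_N=\xi_N$. It is $(w(X_1+\sqrt t\,S_1)w^*,Y)$ in case (2). The $e_a$ are
spectral projections of the first variable, and we equip $M_N$ with the corresponding spectral
projections of $\xi_N$. Put $Y_N(U)=U$ in case (1) and $Y_N(U)=U\eta_NU^*$ in case (2). Lemma
\ref{L-3.4} applies for large $N$, since $\tau(Z)=\sqrt{\lambda/K}$.

Suppose that $H(\lambda)<c_1s^2$. Then there are $N_m\to\infty$ and orbital microstates $U_m$ of order
$m$ and size $N_m$ with $\Psi(Y_{N_m}(U_m);M_{N_m})<s$. They embed $P$ in an ultraproduct $\mathcal N$
of the $M_{N_m}$. By \eqref{F-3.4}, the element $\tilde Y=(Y_{N_m}(U_m))$ satisfies
$\Psi(\tilde Y;\mathcal N)\le s$.

In case (2), $\tilde Y=Y$. In case (1), the unitary $u=\tilde Y^*Y$ commutes with $X_1$ and hence with
$D$. So $\tau(Y^*B(x,\theta,y))=\tau(\tilde Y^*B(x,\theta,uy))$, and $uy$ is again admissible. In both
cases $\Psi(Y;P)\le s$, which contradicts \eqref{F-4.2}. Hence $H(\lambda)\ge c_1s^2=c_1\lambda/4$.

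(c)\enspace We have $q(\lambda)^{1/2}\ge|\tau(YX)|/\|Y\|_2$. The right-hand side is $\sqrt\lambda$ in
case (1), and at least $(\sqrt\lambda-6/K)/\sqrt2$ in case (2). So $q(\lambda_1)\ge q_0$.

Now let $\lambda=L^2/K$, and recall that $\eps$ decays exponentially in $L$. In case (2),
$P_0\subset W^*(D,Z,S_1)$. So \eqref{F-1.1}, Proposition \ref{P-3.2} and \eqref{F-4.1} give
$q(\lambda)^{1/2}\le(512\eps)^{1/2}+2/K$.

In case (1), $q(\lambda)$ depends only on the joint distribution of $M_0$ and $Y$, so we may realize
$Y$ as in Lemma \ref{L-1.4}. Then $P$ is contained in the algebra generated by $D$, by
$\sqrt2\,\beta X+\sqrt2\,\mathrm{Re}\,c$, and by variables free from $W^*(Q,\mathrm{Re}\,c)$. Here
$t=\log(K/L^2)$ tends to infinity and is $O(L)$, so $2\beta^2K=O(L^4)$. By \eqref{F-1.1} and
Proposition \ref{P-3.2}, $q(\lambda)\le512\eps$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-4.1}]
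The times with $\lambda(t)\in I$ form an interval $[t_1,t_2]$, where $\lambda(t_1)=\lambda_1$. Consider
the set of $t$ in this interval with $-f(t)\le\kappa c_1\lambda(t)/4$. It is closed by Lemma
\ref{L-1.1}\,(2). By Lemma \ref{L-4.2} it contains $t_2$ but not $t_1$. Let $t_c$ be its smallest
element and put $h=c_1\lambda(t_c)/4$. Then $f(t_c)\ge-\kappa h$. For $t_1\le t<t_c$, part (a) forces
$q(\lambda(t))\ge q_0$, and part (b) gives $-f(t)\ge c_1\lambda(t)/4\ge h$.
\end{proof}

\section{Applications}

\subsection{Discontinuity of $\chi$}

\begin{cor}\label{C-5.1}
For every $n\ge2$ there are a self-adjoint $n$-tuple with f.d.a.\ and a time $t_c>0$ such that
$$
g(t)=\chi(X_1+\sqrt t\,S_1,\dots,X_n+\sqrt t\,S_n)
$$
is finite on $(0,\infty)$ and $\limsup_{t\nearrow t_c}g(t)<g(t_c)$.
\end{cor}

\begin{proof}
Take $(X_1,X_2)$ from case (2) of Theorem \ref{T-4.1}, and put $X_i=0$ for $i>2$. By Lemma
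\ref{L-1.1}\,(1),
$$
g(t)=f(t)+\sum_i\chi(X_i+\sqrt t\,S_i).
$$
In one variable $\chi=\chi^*$, and $\chi^*$ is finite and continuous at positive times of the
semicircular deformation \cite{V5}. So $g$ has the same jump as $f$.
\end{proof}

In particular the entropy power $e^{2g(t)/n}$ is not concave. Thus Costa's theorem \cite{Co} has no
analog for $\chi$ in two or more variables.

\subsection{The unification problem}

\begin{cor}\label{C-5.2}
Let $f$ be as in Theorem {\rm\ref{T-4.1}\,(1)} and $g$ as in Corollary {\rm\ref{C-5.1}}.
\begin{itemize}
\item[(1)] Neither $f$ nor $g$ is an indefinite integral of a locally integrable function on
$(0,\infty)$.
\item[(2)] Every neighborhood of the jump time of $f$ contains a time at which
$-\chi_\orb\ne i^*$ for the liberated pair.
\item[(3)] At all times slightly before the jump of $g$ one has $-\infty<\chi<\chi^*$.
\end{itemize}
\end{cor}

\begin{proof}
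Indefinite integrals are continuous, which gives (1). By its definition \cite{V6}, the value of $i^*$
at time $t$ is an integral over $[t,\infty)$. So it is continuous on every open interval where it is
finite, which gives (2). Finally, (3) follows from the continuity of $\chi^*$ along the deformation and
the inequality $\chi\le\chi^*$ \cite{BCG} at time $t_c$.
\end{proof}

\begin{remark}
The proof places $t_c$ in an interval but does not determine it. It also leaves open whether the
$\limsup$ over matrix sizes in the definitions of $\chi$ and $\chi_\orb$ can be replaced by $\liminf$.
\end{remark}

\end{document}
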